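# Vector-valued Allen–Cahn equations and multiphase Brakke flow in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard $N$-phase Allen–Cahn system converges to a Brakke flow with quantized density, and to an integral Brakke flow when the surface tensions are equal. The result is global in time and holds in every dimension, for all simplex-valued initial data of bounded energy. For an arbitrary multi-well potential we prove clearing-out and rectifiability in every dimension, and show that the limit is a Brakke flow up to a tangential stress. This stress can slow the interface, so convergence to Brakke flow is false for general potentials and bounded-energy data. For well-prepared data it vanishes as long as a calibrated classical flow exists.

## 1. Introduction

A *multi-well potential* is a smooth function $W:\mathbb R^m\to[0,\infty)$ with finitely many zeros $a_1,\dots,a_N$, each with positive definite Hessian. Let $d\ge2$ and $X=\mathbb T^d$ or $\mathbb R^d$. We study the limit $\varepsilon\to0$ in

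$$\partial_tu=\Delta u-\varepsilon^{-2}\nabla W(u),\qquad \mu^\varepsilon_t=\Big(\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon\Big)dx. \tag{1}$$

### Previous results

In the scalar case, Ilmanen [Il] proved convergence to a Brakke flow and Tonegawa [To] proved integrality. Ilmanen asked for a version for systems [Il, §13], where formal asymptotics predict multiphase mean curvature flow [BR]. The scalar proof rests on a monotonicity formula that is not available for general systems. The best previous results are the following.

* Laux and Simon [LS] treat general potentials, *assuming* convergence of the time-integrated energies.
* Fischer and Marveggio [FM] prove convergence, with a rate, while a calibrated classical flow exists. Their hypotheses exclude $C^2$ potentials with nondegenerate wells.
* Laux and Takasao [LT] obtain a rectifiable Brakke flow for a specially designed $\varepsilon$-dependent potential whose coupling is of lower order. They assume gradient, discrepancy and density bounds on the data, and leave integrality open.
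* For general fixed potentials, rectifiability of the limit is known **for $d=2$**. This is due to Bethuel [Be] in the elliptic case and to Dai, Fu, Wang and Wang [DFWW] in the parabolic case. The latter limit carries a tangential defect, and its energy flux is not identified with the velocity of the phases.

### Notation

Let $\operatorname{dist}_W(y,y')=\inf\int\sqrt{2W(\gamma)}|\gamma'|$ over curves from $y$ to $y'$, and let $\sigma_{ij}=\operatorname{dist}_W(a_i,a_j)$. For an evolving Caccioppoli partition $(\chi_i)$ with interfaces $\Sigma_{ij}(t)$, put
$$\pi_t=\sum_{i<j}\sigma_{ij}\,\mathcal H^{d-1}\llcorner\Sigma_{ij}(t).$$
For a rectifiable measure $\theta\mathcal H^{d-1}\llcorner\Sigma$, let $n$ be a unit normal and $P=\mathrm{Id}-n\otimes n$.

A family $(\mu_t)$, rectifiable for a.e. $t$, is a *Brakke flow* if $\operatorname{div}(P\mu_t)=H\mu_t$ for a.e. $t$, with $H\in L^2_{\rm loc}(d\mu_tdt)$, and the following holds with $v=H$:

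$$\int\varphi\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\varphi+v\cdot\nabla\varphi-\varphi|v|^2\big)\,d\mu_t\,dt \tag{2}$$

for all $0\le t_1<t_2$ and $0\le\varphi\in C^1_c(X\times[0,\infty))$.

### The standard model

Let $w(s)=\frac12s^2(1-s)^2$ and $\alpha_1,\dots,\alpha_N>0$. Equip the hyperplane $\{\sum u_i=1\}\subset\mathbb R^N$ with the Euclidean metric $|z|^2=\sum\alpha_iz_i^2$, and let $W(u)=\sum\alpha_iw(u_i)$. This gives the usual phase-field energy for $N$ phases; see for instance [BDPM]. The wells are the vertices of the simplex $\triangle=\{u_i\ge0,\ \sum u_i=1\}$, and $\sigma_{ij}=(\alpha_i+\alpha_j)/6$. For $N=3$ this covers all surface tensions satisfying the strict triangle inequality.

Put $p(u)=\sum_{j<k<l}u_ju_ku_l$. Newton's identities give $\sum_jw'(u_j)=6p(u)$ on the hyperplane. Hence (1) reads

$$\partial_tu_i=\Delta u_i-\varepsilon^{-2}\big(w'(u_i)-\beta_i\,p(u)\big),\qquad \beta_i=\frac{6\alpha_i^{-1}}{\sum_j\alpha_j^{-1}}. \tag{3}$$

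The last term is the Lagrange multiplier of the constraint. The simplex is invariant by the maximum principle.

**Theorem A.** *Let $u_\varepsilon$ solve (3), with initial values in $\triangle$ and $\sup_\varepsilon\mu_0^\varepsilon(X)<\infty$. Along a subsequence, $\mu^\varepsilon_t\rightharpoonup\mu_t$ for every $t\ge0$ and $u_\varepsilon\to\sum\chi_ia_i$ in $C_{\rm loc}([0,\infty);L^1_{\rm loc})$. Moreover:*

1. *The discrepancy $\frac\varepsilon2|\nabla u_\varepsilon|^2-\varepsilon^{-1}W(u_\varepsilon)$ tends to $0$ in $L^1_{\rm loc}(X\times[0,\infty))$.*
2. *The family $(\mu_t)$ is a Brakke flow, and $H$ is normal.*
3. *For a.e. $t$, the density of $\mu_t$ is $\mu_t$-a.e. a finite sum of numbers $\sigma_{ij}$. If all $\sigma_{ij}$, $i\ne j$, equal $\sigma$, then $\mu_t/\sigma$ is an integral Brakke flow.*
4. *We have $\pi_t\le\mu_t$ for a.e. $t$, and $\partial_t\chi_i+H\cdot\nabla\chi_i=0$.*

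Item 4 is the property by which Stuvard and Tonegawa [ST] exclude the sudden vanishing of phase boundaries.

### Arbitrary potentials

**Theorem B.** *Let $W$ be any multi-well potential.*

(a) *Let $u_\varepsilon$ be uniformly bounded solutions of (1) with $\sup_\varepsilon\mu_0^\varepsilon(X)<\infty$. Along a subsequence, $\mu_t^\varepsilon$ and $u_\varepsilon$ converge as in Theorem A. For a.e. $t$, the measure $\mu_t$ is $(d-1)$-rectifiable with density at least a constant $c>0$.*

*There are $\kappa>0$, a field $v\in L^2(d\mu_tdt)$, and symmetric matrices $Q\ge0$ with $Qn=0$ and $\operatorname{tr}Q\le1-\kappa$, such that (2) holds, $\partial_t\chi_i+v\cdot\nabla\chi_i=0$, and for a.e. $t$*
$$\operatorname{div}\big((P-Q)\mu_t\big)=v\mu_t,\qquad \pi_t\le\big(1-\tfrac12\operatorname{tr}Q\big)\mu_t.$$
*The discrepancy converges weakly to $\operatorname{tr}Q\,d\mu_tdt$.*

(b) *Let $u_\varepsilon$ be uniformly bounded solutions of $\varepsilon^2\Delta u=\nabla W(u)$ in an open set $\Omega\subset\mathbb R^d$, with bounded energy. Suppose their energy measures converge to $\mu$. Then $\mu$ is $(d-1)$-rectifiable, and $\mu(\overline B_r(x))\ge cr^{d-1}$ whenever $x\in\operatorname{spt}\mu$ and $\overline B_r(x)\subset\Omega$. Also $W(u_\varepsilon)\to0$ locally uniformly off $\operatorname{spt}\mu$. For $\triangle$-valued solutions of the standard model, $\mu$ is a stationary varifold with density as in Theorem A(3).*

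The stress $Q$ cannot be removed.

**Theorem C.** *Let $X=\mathbb R^2$ and $W(u)=\frac14(1-|u|^2)^2+\frac1{200}(u_2^2+u_3^2)$ on $\mathbb R^3$. There are solutions as in Theorem B(a) whose limit is not a Brakke flow. For a.e. small $t$, the phase boundary contains a circle whose speed is strictly less than its curvature.*

For the last result, let $\bar\chi$ be a classical multiphase mean curvature flow on $[0,t_*]$ without topological change. Thus its partitions are images of the initial one under a continuous family of diffeomorphisms. Put $\delta_{ij}=\min\{1,\operatorname{dist}(\cdot,\bar\Sigma_{ij}(t))\}$.

Following [FHLS], call $\bar\chi$ *calibrated* if there are compactly supported vector fields $\nu_i\in C^1_{x,t}$ and $B\in C^0_tC^1_x$ with the following properties. The field $\nu_{ij}=(\nu_i-\nu_j)/\sigma_{ij}$ equals, on $\bar\Sigma_{ij}$, the unit normal from phase $i$ to phase $j$. With $D_t=\partial_t+B\cdot\nabla$,

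$$\begin{gathered}|\nu_{ij}|\le1-c\delta_{ij}^2,\qquad \big|D_t|\nu_{ij}|^2\big|\le C\delta_{ij}^2,\\ |D_t\nu_{ij}+(\nabla B)^{\mathsf T}\nu_{ij}|+|B\cdot\nu_{ij}+\operatorname{div}\nu_{ij}|\le C\delta_{ij}.\end{gathered} \tag{4}$$

Calibrations are constructed for regular planar networks in [FHLS] and for double bubbles in [HL], under the conditions on $\sigma_{ij}$ stated there.

**Theorem D.** *In Theorem B(a), suppose that $u_\varepsilon(0)\to\sum\bar\chi_i(0)a_i$ in $L^1_{\rm loc}$ and $\mu^\varepsilon_0(X)\to\bar\pi_0(X)$, where $\bar\chi$ is calibrated. Then $\chi=\bar\chi$ on $[0,t_*]$, and $\mu_t=\bar\pi_t$ and $Q=0$ for a.e. $t\le t_*$.*

We obtain no convergence rates, and we do not claim multiplicity one after singularities. For general $W$, we leave open whether well-prepared data can produce $Q\neq0$ after a singularity.

### Method

The stress tensor has positive trace on every two-plane. After averaging at scale $\varepsilon$, this positivity is uniform. A heat-flow entropy estimate then prevents the energy from concentrating on sets of small $(d-1)$-dimensional size. This replaces the monotonicity formula (§§2–4). The entropy computation adapts that of De Philippis, Gennaioli, Pigati and Rindler [DGPR], which builds on work of Gennaioli and Rindler.

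In (3), each component is a supersolution of the scalar equation. A contact-set estimate in the spirit of Savin [Sa] shows that a point where three phases mix is surrounded, at every large scale, by a definite amount of almost pure two-phase interface. Summing over scales shows that mixing carries no energy (§5). Equipartition and quantization follow.

## 2. An entropy estimate

Fix $\kappa>0$. Let $\mathcal K$ be the set of symmetric $d\times d$ matrices $M$ with $-\mathrm{Id}\le M\le\mathrm{Id}$ whose trace on every two-plane is at least $\kappa$. It is compact and convex. Each $M\in\mathcal K$ has at least $d-1$ eigenvalues $\ge\kappa/2$.

**Lemma 1.** *On $\mathbb R^d/4\mathbb Z^d$, let $\rho>0$ and $S$ be smooth, with $S/\rho\in\mathcal K$ and $\int(\rho+|\operatorname{div}S|^2/\rho)\le J$. Then $\rho_t=e^{t\Delta}\rho$ satisfies*
$$\int\rho_t\log\big(1+\sqrt t\,\rho_t/J\big)\le C(d,\kappa)J\qquad(0<t\le1).$$

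*Proof.* Evolve both $\rho$ and $S$ by the heat equation, and drop the index $t$. By convexity, $M=S/\rho\in\mathcal K$. Put $q=\log(\sqrt t\rho/J)$. We have
$$(\partial_t-\Delta)(\rho|M|^2)=-2\rho|\nabla M|^2,\qquad M\nabla q=\rho^{-1}\operatorname{div}S-\operatorname{div}M.$$
By Jensen's inequality, $\int|\operatorname{div}S|^2/\rho\le J$ at all times. Therefore
$$\mathcal D(t):=\int\rho\big(|\nabla M|^2+|M\nabla q|^2\big)\quad\text{satisfies}\quad\int_0^1\mathcal D\,dt\le CJ.$$

Let $\phi(q)=\log(1+e^q)$, so that $0\le\phi',\phi''\le1$. For $\mathcal F(t)=\int\rho\,\phi(q)$, integration by parts gives
$$\mathcal F'=\int\rho\,\phi'(q)\Big(\frac1{2t}+\Delta q\Big).$$
On $\mathbb R^d$, the function $\rho\,e^{|x|^2/4t}$ is a positive superposition of exponentials, hence log-convex. Thus $\nabla^2q\ge-\mathrm{Id}/(2t)$.

Choose a smooth $\gamma:\mathbb R\to[0,1]$ with $\gamma(0)=0$ and $\gamma=1$ on $[\kappa/2,\infty)$. Let $b_1,\dots,b_d$ be the columns of the matrix $\Gamma=\gamma(M)$. Then $|\nabla b_k|\le C|\nabla M|$ and $|b_k\cdot\nabla q|\le C|M\nabla q|$. The matrix $\mathrm{Id}-\Gamma^2$ is nonnegative with trace at most one. Hence
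$$\mathcal F'\ge\sum_k\int\rho\,\phi'\,\nabla^2q(b_k,b_k).$$

Put $G=\int_0^\rho\phi'(\log(\sqrt t\,s/J))\,ds$. Then $0\le G\le\rho$ and $\nabla G=\rho\phi'\nabla q$. For any smooth vector field $b$,
$$\begin{aligned}-\int\rho\phi'\nabla^2q(b,b)={}&\int\rho(\phi'+\phi'')(b\cdot\nabla q)^2+2\int\rho\phi'(\operatorname{div}b)(b\cdot\nabla q)\\&+\int\big[(b\cdot\nabla)b-(\operatorname{div}b)b\big]\cdot\nabla G.\end{aligned}$$
The last integral equals $\int G\,[(\operatorname{div}b)^2-\operatorname{tr}((\nabla b)^2)]$. It follows that $\mathcal F'\ge-C\mathcal D$. Finally $\rho_1\le CJ$, so $\mathcal F(1)\le CJ$. Integrate from $t$ to $1$. ∎

## 3. Non-concentration and clearing-out

Call a $C^2$ map $u$ of the space variable *admissible* if $|u|+\varepsilon|\nabla u|+\varepsilon^2|\nabla^2u|\le L$. Constants may depend on $d$, $W$ and $L$. Define
$$\begin{gathered}\zeta=\frac{W(u)}\varepsilon,\qquad e=\frac\varepsilon2|\nabla u|^2+\zeta,\qquad\mu_\varepsilon=e\,dx,\qquad A_{jk}=\varepsilon\,\partial_ju\cdot\partial_ku,\\ T=e\,\mathrm{Id}-A,\qquad g=\Delta u-\varepsilon^{-2}\nabla W(u),\qquad h=\varepsilon|g|^2,\qquad f_j=-\varepsilon\,\partial_ju\cdot g.\end{gathered}$$
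The discrepancy is $\xi=e-2\zeta=\operatorname{tr}A-e$. Direct computation gives

$$\operatorname{div}T=f,\qquad|f|^2\le2eh,\qquad-e\,\mathrm{Id}\le T\le e\,\mathrm{Id},\qquad\operatorname{tr}_\Pi T\ge2\zeta \tag{5}$$

for every two-plane $\Pi$.

Rescaling $B_r(x)$ to $B_1$ replaces $\varepsilon$ by $\varepsilon/r$ and preserves admissibility. It multiplies $\int e$ by $r^{1-d}$ and $\int h$ by $r^{3-d}$.

Choose $\tau_0>0$ so that $\nabla^2W\ge c$ and $|\nabla W|^2\ge cW$ on $\{|y|\le L,\ W(y)\le\tau_0\}$. Let $\mathcal I=\{W(u)\ge\tau_0\}$. From
$$\varepsilon\Delta(W(u))=\varepsilon\nabla^2W[\nabla u,\nabla u]+\varepsilon^{-1}|\nabla W|^2+\varepsilon\nabla W\cdot g$$
and Young's inequality we obtain

$$c\,e\le\varepsilon^2\Delta\zeta+\varepsilon^2h\qquad\text{on }\{W(u)\le\tau_0\}. \tag{6}$$

On $\mathcal I$, admissibility gives $e+\varepsilon^2|\Delta\zeta|\le C\zeta$. Hence, for $0\le\varphi\in C_c^2$,

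$$\int\varphi e\le C\int_{\mathcal I}\varphi\zeta+C\varepsilon^2\int\big(|\Delta\varphi|\zeta+\varphi h\big). \tag{7}$$

If $h=0$ and $B_r(x)\cap\mathcal I=\emptyset$, then (6) and the comparison principle give

$$W(u(x))\le C\exp(-cr/\varepsilon). \tag{8}$$

**Proposition 2 (non-concentration).** *Let $u$ be admissible in $B_1$. Let the Borel set $E\subset B_{1/2}$ be covered by $k$ balls of radius $r\in[\varepsilon,1]$. Then*
$$\mu_\varepsilon(E)\le\omega(kr^{d-1})\int_{B_1}(e+h),\qquad\text{where }\ \omega(s)=\frac C{\log(2+1/s)}.$$

*Proof.* We may assume that the integral is positive. View $B_1$ as a subset of $\mathbb R^d/4\mathbb Z^d$. Let $K$ be the periodization of the probability density $c\,\varepsilon^{-d}\exp(-\sqrt{1+|x/\varepsilon|^2})$. It satisfies $\varepsilon|\nabla K|+\varepsilon^2|\nabla^2K|\le CK$. Take a cutoff $\eta\in C_c^\infty(B_1;[0,1])$ equal to one on $B_{1/2}$, and set
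$$b=\varepsilon^2(e+h)\mathbf 1_{B_1},\qquad\rho=K*(\eta^2e+b),\qquad S=K*(\eta^2T+b\,\mathrm{Id}).$$

The function $\varphi=\eta^2K(x-\cdot)$ satisfies $\varepsilon^2|\Delta\varphi|\le C(\eta^2+\varepsilon^2\mathbf 1_{B_1})K(x-\cdot)$. Inserting it in (7) gives $\rho\le CK*(\eta^2\zeta+b)$. By (5), $S/\rho\in\mathcal K$ for some $\kappa=\kappa(d,W,L)>0$.

Next, $\operatorname{div}S=K*(\eta^2f+2\eta T\nabla\eta)+\nabla K*b$. By (5) and Cauchy–Schwarz,
$$|\operatorname{div}S|^2\le C\rho\;K*\big((e+h)\mathbf 1_{B_1}\big).$$
So Lemma 1 applies with $J=C\int_{B_1}(e+h)$.

Let $E'$ be the union of the covering balls with tripled radii. Since $r\ge\varepsilon$, the kernel $e^{r^2\Delta}K$ has mass at least $c$ in $B_{2r}$. Hence $\mu_\varepsilon(E)\le C\int_{E'}\rho_{r^2}$. Splitting this integral at the level $\rho_{r^2}=DJ/r$ gives
$$\mu_\varepsilon(E)\le CJ\Big(Dkr^{d-1}+\frac1{\log(1+D)}\Big).$$
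If $kr^{d-1}\le1$, take $D=(kr^{d-1})^{-1/2}$. Otherwise the claim is trivial. ∎

**Proposition 3 (clearing-out).** *There is $\eta_0>0$ with the following property. Let $u$ be admissible in $B_R(x)$, with $R\ge\varepsilon$ and $x\in\mathcal I$. Suppose that $r^2\int_{B_r(x)}h\le\mu_\varepsilon(B_r(x))$ for all $r\le R$. Then $\mu_\varepsilon(B_R(x))\ge\eta_0R^{d-1}$.*

*Proof.* By the gradient bound, a ball of radius $\varepsilon$ centred in $\mathcal I$ has energy at least $c\varepsilon^{d-1}$. Put $\Theta(r)=r^{1-d}\mu_\varepsilon(B_r(x))$. For $4\varepsilon\le r\le R$, the set $\mathcal I\cap B_{r/2}(x)$ is therefore covered by at most $C\Theta(r)(r/\varepsilon)^{d-1}$ balls of radius $2\varepsilon$.

Use (7) with a cutoff between $B_{r/4}(x)$ and $B_{r/2}(x)$, and then the rescaled Proposition 2. This gives
$$\Theta(r/4)\le C\big(\omega(C\Theta(r))+\varepsilon^2/r^2\big)\Theta(r).$$
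So there are $\eta_1>0$ and $K\ge4$ such that $\Theta(r/4)\le\Theta(r)$ whenever $\Theta(r)\le\eta_1$ and $r\ge K\varepsilon$. If $\Theta(R)\le\eta_1$, iteration yields $r\in[\varepsilon,K\varepsilon)$ with $\Theta(R)\ge\Theta(r)\ge cK^{1-d}$. Take $\eta_0=\min\{\eta_1,cK^{1-d}\}$. ∎

## 4. Limits at a fixed time

A *bounded sequence* in $\Omega$ is a sequence of admissible maps $u_\varepsilon$, $\varepsilon\to0$, with a common $L$ and with $\int_\Omega(e+h)\le\Lambda$.

**Lemma 4 (tails).** *For a bounded sequence, a compact $F\subset\Omega$ and $0<\tau<\tau_0$,*
$$\limsup_{\varepsilon\to0}\mu_\varepsilon\big(F\cap\{W(u_\varepsilon)\le\tau\}\big)\le\frac{C\Lambda}{\log(\tau_0/\tau)}.$$

*Proof.* Let $\lambda(s)$ equal $1$ for $s\le\tau$, equal $\log(\tau_0/s)/\log(\tau_0/\tau)$ on $[\tau,\tau_0]$, and vanish afterwards. Let $\varphi$ be a cutoff equal to one on $F$. Multiply (6) by $\varphi\lambda(W(u))$ and integrate by parts:
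$$c\int\varphi\lambda e\le\varepsilon\int\varphi|\lambda'|\,|\nabla(W(u))|^2+\varepsilon\int|\nabla\varphi|\,|\nabla(W(u))|+\varepsilon^2\Lambda.$$
Since $|\nabla W|^2\le CW$ on bounded sets, we have $\varepsilon|\nabla(W(u))|^2\le CW(u)e$ and $|\nabla(W(u))|\le Ce$. Now use $s|\lambda'(s)|\le1/\log(\tau_0/\tau)$. ∎

The next fact is standard; compare [MR].

**Lemma 5 (tangency).** *Let $\nu$ be a Radon measure on an open subset of $\mathbb R^k$. Let $Y\in L^1_{\rm loc}(\nu;\mathbb R^k)$, and suppose that $\operatorname{div}(Y\nu)$ is a Radon measure. If $S$ is countably $(k-1)$-rectifiable and $\mathcal H^{k-1}\llcorner S\ll\nu$, then $Y$ is tangent to $S$ at $\mathcal H^{k-1}$-a.e. point of $S$.*

*Proof.* We may take $S$ to be a compact subset of a $C^1$ hypersurface. Write the Lebesgue decomposition $\nu=\vartheta\mathcal H^{k-1}\llcorner S+\nu'$, where $\vartheta>0$ a.e. At a.e. $x\in S$,
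$$(|Y|\nu')(B_r(x))=o(r^{k-1}),\qquad|\operatorname{div}(Y\nu)|(B_r(x))=O(r^{k-1}).$$
At a.e. such point the blow-ups of $Y\nu$ converge to $\vartheta(x)Y(x)\mathcal H^{k-1}\llcorner T_xS$, and their divergences tend to zero. This forces $Y(x)\in T_xS$. ∎

We use the following theorem [ADHR, Proposition 3.1]. *Suppose that the divergence of a matrix-valued measure is a Radon measure, and that its polar has rank at least $\ell$ almost everywhere. Then its total variation, restricted to the set of positive upper $\ell$-density, is an $\ell$-rectifiable measure.*

**Lemma 6.** *Let $\mu$ be a Radon measure with positive upper $(d-1)$-density $\mu$-a.e. Let $\mathsf a\ge0$ be a symmetric matrix field with $\operatorname{tr}\mathsf a\le2-\kappa$, such that $\operatorname{div}((\mathrm{Id}-\mathsf a)\mu)$ is a Radon measure. Then $\mu$ is $(d-1)$-rectifiable, and $\mathsf a=n\otimes n+Q$ with $Q\ge0$, $Qn=0$ and $\operatorname{tr}Q\le1-\kappa$.*

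*Proof.* The matrix $\mathrm{Id}-\mathsf a$ has rank at least $d-1$ and norm comparable to one. The quoted theorem gives rectifiability. Lemma 5, applied to each row, gives $\mathsf an=n$. The rest follows. ∎

**Proposition 7.** *Suppose that $\mu_\varepsilon\rightharpoonup\mu$ and $A\,dx\rightharpoonup\mathsf a\mu$ along a bounded sequence. Then the conclusions of Lemma 6 hold, the density of $\mu$ is at least $c$, and $\xi\,dx\rightharpoonup(\operatorname{tr}Q)\mu$.*

*Proof.* By (7), the limit of $\zeta\,dx$ is at least $c\mu$. Since $\operatorname{tr}A=2e-2\zeta$, we get $\operatorname{tr}\mathsf a\le2-\kappa$ for some $\kappa>0$. By (5), $\operatorname{div}((\mathrm{Id}-\mathsf a)\mu)$ is a measure. It remains to bound the density from below.

Fix $R>0$ and consider the open set
$$O_R=\{x:\overline B_{2R}(x)\subset\Omega,\ \mu(\overline B_R(x))<\eta_0R^{d-1}\}.$$
Let $F\subset O_R$ be compact. For small $\varepsilon$ we have $\mu_\varepsilon(B_R(x))<\eta_0R^{d-1}$ for all $x\in F$. By Proposition 3, each point of $F\cap\mathcal I$ is the centre of a ball of radius at most $R$ on which $\int e<R^2\int h$. Besicovitch's covering theorem gives $\mu_\varepsilon(F\cap\mathcal I)\le CR^2\Lambda$. Then (7) gives $\mu(O_R)\le CR^2\Lambda$.

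By the Borel–Cantelli lemma, $\mu$-a.e. point lies in only finitely many of the sets $O_{2^{-k}}$. This is the required density bound. ∎

## 5. The standard model

In this section $W$ is the potential of (3), and all maps take values in $\triangle$.

Let $\mathcal U$ be the set of entire solutions $U:\mathbb R^d\to\triangle$ of $\Delta U=\nabla W(U)$. It is compact in $C^2_{\rm loc}$. After enlarging $L$, its elements are admissible with $\varepsilon=1$. Since $\Delta U_i\le CU_i$, each component is either positive or identically zero. Consequently, **either $p(U)>0$ everywhere, or $U$ takes values in one edge of $\triangle$.**

### 5.1. A contact-set estimate

**Lemma 8.** *Given $D,\delta>0$, there are $c_1,C_1,R_1>0$ with the following property. Let $U\in\mathcal U$ and $R\ge R_1$ satisfy $p(U(0))\ge\delta$ and $\int_{B_R}e\le DR^{d-1}$. Then*
$$\big|\{x\in B_{3R}:\ W(U)\ge c_1,\ p(U)\le C_1/R\}\big|\ge c_1R^{d-1}.$$

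*Proof.* Constants may depend on $D$ and $\delta$, but not on $R$, which is taken large.

*Step 1: a large ball in one phase.* For small $\gamma$, the ball $B_R$ contains at least $c(d)\gamma^{-d}$ disjoint balls of radius $4\gamma R$. One of them, $B_{4\gamma R}(y_0)$, has energy at most $C(d)D\gamma^dR^{d-1}$. Fix $\gamma$ so that this is less than $\eta_0(\gamma R)^{d-1}$.

By Proposition 3, $B_{3\gamma R}(y_0)$ does not meet $\mathcal I$. By (8) and connectedness, there is an index $i$ with $1-U_i\le C\exp(-cR)$ on $B_{2\gamma R}(y_0)$.

Since $p(U)>0$, we have $0<U_i<1$ everywhere. The function $\psi=\log\frac{U_i}{1-U_i}$ satisfies $\psi\ge c_2R$ on $B_{2\gamma R}(y_0)$. Also $\psi(0)\le C$, because $p(U)\le C(1-U_i)$. The equation for $U_i$ gives

$$\Delta\psi=\tanh(\psi/2)\big(|\nabla\psi|^2-1\big)-\frac{\beta_i\,p(U)}{U_i(1-U_i)}. \tag{9}$$

*Step 2: contact points.* Fix $K\ge4$ with $\exp(c_2K)>2K$. Put
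$$\ell=R/K,\qquad z=\ell\exp(\psi/\ell),\qquad\Psi(x)=|x|+\frac{|x|^2}{2R^2}.$$
For $y\in\overline B_{\gamma R}(y_0)$, let $x$ be a minimum point of $z+\Psi(\cdot-y)$ on $\mathbb R^d$. Let $\mathcal C$ be the compact set of all such $x$.

The minimum is at most $z(0)+\Psi(y)\le2R$, whereas $z>2R$ on $B_{2\gamma R}(y_0)$. Hence
$$\gamma R\le|x-y|\le2R,\qquad\mathcal C\subset B_{3R}.$$
At $x$ we have
$$\nabla z=-\nabla\Psi(x-y),\qquad\mathsf B:=\nabla^2z+\nabla^2\Psi(x-y)\ge0.$$
In particular $a:=|\nabla z|\in(1,1+2/R]$. The eigenvalues of $\nabla^2\Psi(x-y)$ are $R^{-2}$ and, with multiplicity $d-1$, $|x-y|^{-1}+R^{-2}$. Thus $\Delta\Psi\le C/R$ and $\det\nabla^2\Psi\ge cR^{-d-1}$.

*Step 3: the equation at a contact point.* Write $s=\psi(x)/\ell$, so that $|\nabla\psi|=ae^{-s}$. By (9),
$$\Delta z\le\tanh(\psi/2)\,(a^2e^{-s}-e^{s})-4\beta_ie^{s}p(U)+a^2e^{-s}/\ell.$$
Using $a^2-1\le C/R$ and $e^{-s}\le1+2|\sinh s|$, we obtain

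$$\operatorname{tr}\mathsf B+2\tanh(\psi/2)\sinh s+4\beta_ie^{s}p(U)\le\frac CR\big(1+|\sinh s|\big). \tag{10}$$

All three terms on the left are nonnegative. If $|\psi|\ge2$, the second is at least $|\sinh s|$. For large $R$ this forces $|s|\le C/R$, that is, $|\psi|\le C$. So $|\psi(x)|\le C$ in every case. Returning to (10), we find that on $\mathcal C$
$$W(U)\ge c,\qquad p(U)\le C/R,\qquad\operatorname{tr}\mathsf B\le C/R.$$

*Step 4: the area formula.* The map $\nabla\Psi$ is a diffeomorphism from $\mathbb R^d\setminus\{0\}$ onto the exterior of the closed unit ball. So
$$Y(x)=x-(\nabla\Psi)^{-1}(-\nabla z(x))$$
is smooth near $\mathcal C$, and maps $\mathcal C$ onto $\overline B_{\gamma R}(y_0)$. On $\mathcal C$ we have $\nabla Y=(\nabla^2\Psi)^{-1}\mathsf B$. Hence $|\det\nabla Y|\le CR^{d+1}R^{-d}=CR$. The area formula gives $|\mathcal C|\ge cR^{d-1}$. ∎

### 5.2. Mixing of three phases carries no energy

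Consider a bounded sequence and a compact set $F\subset\Omega$. Let $\mathcal N_\varepsilon$ be the set of $x\in F$ with
$$\int_{|y|<\varepsilon^{-1/(2d)}}|\varepsilon^2g(x+\varepsilon y)|^2\,dy>\varepsilon.$$
The integral of the left side over $x\in F$ is at most $C\Lambda\varepsilon^{5/2}$. Thus $|\mathcal N_\varepsilon|\le C\Lambda\varepsilon^{3/2}$. Since $e\le C/\varepsilon$, we get $\mu_\varepsilon(\mathcal N_\varepsilon)\to0$. Admissibility gives the following.

> **(∗)** If $x_\varepsilon\in F\setminus\mathcal N_\varepsilon$, then a subsequence of $u_\varepsilon(x_\varepsilon+\varepsilon\,\cdot)$ converges in $C^1_{\rm loc}$ to an element of $\mathcal U$.

**Proposition 9.** *For every $\delta>0$, we have $\mu_\varepsilon(F\cap\{p(u_\varepsilon)\ge\delta\})\to0$.*

*Proof.* By covering and scaling, assume that $\Omega=B_1$ and $F\subset B_{1/2}$. Suppose that $Z=F\cap\{p(u_\varepsilon)\ge\delta\}$ has energy at least $3m_0>0$ along a subsequence.

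Fix $R\ge1$. Call $x\in Z$ *heavy* if $\mu_\varepsilon(B_{R\varepsilon}(x))>D(R\varepsilon)^{d-1}$. The heavy points are covered by at most $\Lambda D^{-1}(R\varepsilon)^{1-d}$ balls of radius $2R\varepsilon$. By Proposition 2, their energy is at most $\Lambda\,\omega(2^{d-1}\Lambda/D)$. Choose $D$, **independently of $R$**, so that this is at most $m_0$.

Let $Z'$ consist of the points of $Z\setminus\mathcal N_\varepsilon$ that are not heavy. Then $\mu_\varepsilon(Z')\ge m_0$ for small $\varepsilon$.

Take the constants of Lemma 8 for $D$ and $\delta$, and let $R\ge R_1$. By compactness of $\mathcal U$ and the dichotomy above, there is $\delta_R>0$ such that $p(U)\ge2\delta_R$ on $B_{3R}$ whenever $U\in\mathcal U$ and $p(U(0))\ge\delta$. Define
$$G_R=\{W(u_\varepsilon)\ge c_1/2,\ \ \delta_R\le p(u_\varepsilon)\le2C_1/R\}.$$
For small $\varepsilon$, every $x\in Z'$ satisfies
$$|G_R\cap B_{3R\varepsilon}(x)|\ge c_1R^{d-1}\varepsilon^d.$$
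Indeed, by (∗), a sequence of points violating this would produce an entire solution contradicting Lemma 8.

Choose a maximal $R\varepsilon$-separated set $x_1,\dots,x_k$ in $Z'$. The balls $B_{R\varepsilon}(x_j)$ cover $Z'$, so $kD(R\varepsilon)^{d-1}\ge m_0$. The balls $B_{3R\varepsilon}(x_j)$ have bounded overlap. Therefore
$$\mu_\varepsilon(G_R)\ge\frac{c_1}{2\varepsilon}|G_R|\ge c(d)\,c_1^2\,k(R\varepsilon)^{d-1}\ge c(d)\,c_1^2m_0/D=:c_*.$$

The constant $c_*>0$ does not depend on $R$. Moreover, $G_R$ and $G_{R'}$ are disjoint when $2C_1/R'<\delta_R$. Choose finitely many radii, more than $\Lambda/c_*$ of them, for which these sets are pairwise disjoint. For small $\varepsilon$ this contradicts $\mu_\varepsilon(B_1)\le\Lambda$. ∎

**Proposition 10 (equipartition).** *Along every bounded sequence, $\xi\to0$ in $L^1_{\rm loc}$. In particular, $Q=0$ in Proposition 7.*

*Proof.* Suppose that $U\in\mathcal U$ and $p(U(0))=0$. Then $U=sa_i+(1-s)a_j$, where $s$ is a bounded entire solution of $\Delta s=w'(s)$. Modica's inequality [Mo] states that $|\nabla s|^2\le2w(s)$. Hence $\frac12|\nabla U|^2\le W(U)$.

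By (∗), for each $\gamma>0$ there is therefore $\delta>0$ such that, for small $\varepsilon$,
$$\varepsilon\xi\le\gamma\qquad\text{on }(F\setminus\mathcal N_\varepsilon)\cap\{p(u_\varepsilon)<\delta\}.$$
Where also $W(u_\varepsilon)\ge\tau$, this gives $\xi\le\gamma e/\tau$. Everywhere else we use $\xi\le e$. Proposition 9 and Lemma 4 yield
$$\limsup_{\varepsilon\to0}\int_F\xi^+\le\frac{\gamma\Lambda}\tau+\frac{C\Lambda}{\log(\tau_0/\tau)}.$$
Let $\gamma\to0$ and then $\tau\to0$. Thus $\xi^+\to0$ in $L^1_{\rm loc}$.

By Proposition 7, every weak limit of $\xi\,dx$ is nonnegative, so it is zero. Finally, $|\xi|=2\xi^+-\xi$. ∎

### 5.3. Quantization

**Proposition 11.** *If $\mu_\varepsilon\rightharpoonup\mu$ along a bounded sequence, then the density of $\mu$ is $\mu$-a.e. a finite sum of numbers $\sigma_{ij}$.*

*Proof.* *Step 1: blow-up.* We may assume that $h\,dx$ converges weakly. At $\mu$-a.e. point, its limit has finite upper $(d-1)$-density, and $\mu$ has a tangent plane and a density $\theta>0$. Rescale at such a point and take a diagonal sequence. We obtain a new bounded sequence in $B_3$ with
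$$\mu_\varepsilon\rightharpoonup\theta\,\mathcal H^{d-1}\llcorner\{x_d=0\},\qquad\int_{B_3}h\to0.$$
By (5), $f\to0$ in $L^1$. By Proposition 10, $A_{jj}\to0$ in $L^1_{\rm loc}$ for $j<d$. By Cauchy–Schwarz, $A_{jk}\to0$ in $L^1_{\rm loc}$ for $j<d$ and all $k$.

*Step 2: most normal lines carry energy close to $\theta$.* This is Allard's strong constancy argument [Al]. Take a cutoff $\eta\in C_c^\infty(-1,1)$ equal to one on $[-\frac12,\frac12]$. Put $E_\varepsilon(x')=\int\eta(x_d)e\,dx_d$. By (5),
$$\nabla E_\varepsilon=\operatorname{div}F_\varepsilon+G_\varepsilon\quad\text{in }B'_2\subset\mathbb R^{d-1},\qquad\text{with }F_\varepsilon,G_\varepsilon\to0\text{ in }L^1.$$
Cut off $F_\varepsilon$ and $G_\varepsilon$ outside $B_1'$. Define $Y_\varepsilon=\Delta^{-1}(\operatorname{div}\operatorname{div}F_\varepsilon+\operatorname{div}G_\varepsilon)$ using the fundamental solution. Then $Y_\varepsilon\to0$ in distributions. By the weak $(1,1)$ Calderón–Zygmund estimate, also $Y_\varepsilon\to0$ locally in measure.

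The function $E_\varepsilon-Y_\varepsilon$ is harmonic in $B_1'$. It tends to $\theta$ in distributions, hence locally uniformly. So $E_\varepsilon\to\theta$ in measure on $B'_{1/2}$.

*Step 3: a good line.* Fix $\tau<\tau_0$. By Steps 1 and 2, Propositions 9 and 10, Lemma 4 and Chebyshev's inequality, there are $x'_\varepsilon\in B'_{1/2}$ such that on the segments $\{x'_\varepsilon\}\times(-1,1)$
$$\int e\to\theta,\qquad\int\Big(|\xi|+p(u_\varepsilon)e+\sum_{j<d}A_{jj}\Big)+\int_{|x_d|>1/2}e\to0,$$
$$\limsup\int_{\{W(u_\varepsilon)\le\tau\}}e\le\frac{C\Lambda}{\log(\tau_0/\tau)}.$$

Let $y_\varepsilon(s)=u_\varepsilon(x'_\varepsilon,\varepsilon s)$. Each point of $\{W(y_\varepsilon)\ge\tau\}$ has energy at least $c(\tau)$ within distance one. So this set lies in $|s|\le1+1/(2\varepsilon)$ for small $\varepsilon$. Along a subsequence, it also lies within bounded distance of finitely many of its points $s^1_\varepsilon,\dots,s^k_\varepsilon$, whose mutual distances diverge.

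Each translate $y_\varepsilon(s^l_\varepsilon+\cdot)$ subconverges in $C^1_{\rm loc}(\mathbb R)$ to a curve $y$ with
$$|y'|^2=2W(y),\qquad p(y)=0,\qquad W(y(0))\ge\tau.$$
Thus $y(0)$ lies in an open edge $(a_i,a_j)$. While $y$ stays in this open edge, $y_i'=\pm y_i(1-y_i)$ with a fixed sign. So $y$ never reaches a vertex. It is the complete transition profile, with energy $\sigma_{ij}$.

The energy outside these $k$ profiles lies in $\{W\le\tau\}$. Hence $\theta$ is within $C\Lambda/\log(\tau_0/\tau)$ of a finite sum of surface tensions. These sums, together with zero, form a closed set. Let $\tau\to0$. ∎

## 6. Proofs of Theorems A and B

### Theorem B(b)

By interior estimates, $u_\varepsilon$ is a bounded sequence with $h=0$ on each $\Omega'\Subset\Omega$. Proposition 7 gives rectifiability.

If $x\in\operatorname{spt}\mu$, then (7) shows that $\operatorname{dist}(x,\mathcal I)\to0$. Proposition 3 then gives the lower bound at $x$. It also shows that every limit of points of $\mathcal I$ lies in $\operatorname{spt}\mu$. So (8) gives the uniform convergence off the support.

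For the standard model, (5) and Proposition 10 give $\operatorname{div}(P\mu)=0$, and Proposition 11 gives the density. ∎

### Theorem B(a)

By interior parabolic estimates, $u_\varepsilon(t)$ is admissible for $t\ge\varepsilon^2$, with a uniform $L$. Now $g=\partial_tu_\varepsilon$, and

$$\partial_te+\operatorname{div}f=-h,\qquad\mu^\varepsilon_t(X)+\int_0^t\!\!\int h=\mu_0^\varepsilon(X)\le E_0. \tag{11}$$

*Compactness.* For $\varphi\in C^1_c(X)$, the functions $t\mapsto\int\varphi\,d\mu^\varepsilon_t$ have locally uniformly bounded variation. Helly's theorem and a diagonal argument give $\mu_t^\varepsilon\rightharpoonup\mu_t$ for every $t$.

Put $d\mu=d\mu_tdt$. Since $|f|^2\le2eh$, we may assume that $A\,dx\,dt\rightharpoonup\mathsf a\mu$ and $f\,dx\,dt\rightharpoonup v\mu$, with $v\in L^2(\mu)$.

*Structure.* Passing to the limit in (5) and (7), integrated in time, gives for a.e. $t$
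$$\operatorname{div}((\mathrm{Id}-\mathsf a)\mu_t)=v\mu_t,\qquad\operatorname{tr}\mathsf a\le2-\kappa.$$
By Fatou's lemma, for a.e. $t$ some subsequence of $u_\varepsilon(t)$ is a bounded sequence. Its energy measures still converge to $\mu_t$. By Proposition 7, $\mu_t$ is rectifiable with density at least $c$.

Lemma 6, applied to $\mathsf a(\cdot,t)$, gives $\mathsf a=n\otimes n+Q$. In particular $\mathsf a\le\mathrm{Id}$, and the discrepancy converges to $(\operatorname{tr}Q)\mu$.

*Dissipation.* For every vector $Y$ we have $2Y\cdot f-AY\cdot Y\le h$. Therefore, for bounded continuous $\varphi\ge0$,

$$\int_{t_1}^{t_2}\!\!\int\varphi\,(2Y\cdot v-\mathsf aY\cdot Y)\,d\mu\le\liminf_{\varepsilon\to0}\int_{t_1}^{t_2}\!\!\int\varphi h. \tag{12}$$

This holds first for $Y\in C_c(X\times(t_1,t_2))$, and then by density for $Y\in L^2(\mu)$.

Test (11) with $\varphi$ and take $Y=v$ in (12). The flux term converges on every time interval, because $\|f(t)\|_{L^1}$ is bounded in $L^2(dt)$. This proves (2).

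*The phases.* Let $\phi_i=\operatorname{dist}_W(\cdot,a_i)$. For each unit vector $b\in\mathbb R^d$,
$$|\partial_b\phi_i(u_\varepsilon)|\le\tfrac12Ab\cdot b+\zeta,\qquad|\partial_t\phi_i(u_\varepsilon)|\le\sqrt{2eh}.$$
So $\phi_i(u_\varepsilon)$ is locally bounded in space-time $BV$, in $L^\infty_tBV_x$ and in $C^{1/2}_tL^1_x$. Also $\int W(u_\varepsilon(t))\le\varepsilon E_0$.

The Arzelà–Ascoli theorem gives $u_\varepsilon\to\sum\chi_ia_i$ in $C_{\rm loc}([0,\infty);L^1_{\rm loc})$ along a subsequence. The same bounds show that $\chi_i\in BV_{\rm loc}$ and $|\nabla_{x,t}\chi_i|\ll\mu$.

In the limit, the first bound gives, for a.e. $t$,
$$\sigma_{ij}|n\cdot b|\,\mathcal H^{d-1}\llcorner\Sigma_{ij}(t)\le\big(\tfrac12\mathsf ab\cdot b+1-\tfrac12\operatorname{tr}\mathsf a\big)\mu_t.$$
Use a countable dense set of directions, and let $b\to n$ at each point. This gives $\pi_t\le(1-\frac12\operatorname{tr}Q)\mu_t$.

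Finally, (11) shows that the space-time divergence of $(v,1)\mu$ is a measure. By Lemma 5, $(v,1)$ is tangent to the space-time reduced boundary of $\{\chi_i=1\}$. This is the equation $\partial_t\chi_i+v\cdot\nabla\chi_i=0$. ∎

### Theorem A

Theorem B(a) applies. Fix a compact $F\subset X$ and $\Lambda>0$. By Proposition 10, $\int_F|\xi(t)|\to0$ uniformly over the times $t\ge\varepsilon^2$ at which $\int h(t)\le\Lambda$. Indeed, any choice of such times gives a bounded sequence.

The remaining times have measure at most $\varepsilon^2+E_0/\Lambda$, and $\int|\xi(t)|\le E_0$ at all times. Letting $\Lambda\to\infty$ proves item 1.

Hence $Q=0$ and $v=H$. Taking $Y=sPv$ in (12) and letting $s\to\infty$ gives $Pv=0$. Items 2 and 4 follow. Item 3 is Proposition 11, applied at a.e. time along the subsequence given by Fatou's lemma. ∎

## 7. Proof of Theorem C

The wells $(\pm1,0,0)$ are nondegenerate, and the ball $\{|u|\le1\}$ is invariant. Write $u=(u_1,z)\in\mathbb R\times\mathbb C$.

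Among transitions $\vartheta$ from $0$ to $\pi$, the infimum of $\int_{\mathbb R}(\frac12\vartheta'^2+\frac1{100}\sin^2\vartheta)$ is $\sqrt2/5<1/3$. Fix a smooth transition, constant near $\pm\infty$, for which this integral is less than $1/3$. For $k\in\mathbb N$ and $\varepsilon=1/(10k)$, take in polar coordinates $(r,\phi)$ the data
$$u_\varepsilon(0)=\big(\cos\vartheta,\ e^{ik\phi}\sin\vartheta\big),\qquad\vartheta=\vartheta\big((r-1)/\varepsilon\big).$$
Their energy density is $\varepsilon^{-1}[\frac12\vartheta'^2+\frac1{200}(1+r^{-2})\sin^2\vartheta]$. So $\mu_t(\mathbb R^2)\le2\pi/3$ for all $t$.

The initial phase boundary is the unit circle. By continuity of the phases in time and lower semicontinuity of perimeter, the phase boundary $\Sigma(t)$ satisfies

$$\liminf_{t\to0}\mathcal H^1(\Sigma(t))\ge2\pi. \tag{13}$$

By uniqueness, the solutions keep the symmetry $\partial_\phi u=(0,ikz)$. So $\mu_t$ and $\operatorname{tr}Q$ are rotation invariant. If a rotation-invariant measure has positive one-dimensional density at $x\ne0$, it charges the circle through $x$. Hence, for a.e. $t$, $\mu_t$ is a countable sum of uniform measures on concentric circles. Computing the two divergences gives

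$$H=-\frac x{|x|^2},\qquad v=(1-\operatorname{tr}Q)H. \tag{14}$$

The symmetry also gives $Ax^\perp\cdot x^\perp=|z|^2/(100\varepsilon)$. Since $W(u)\ge\frac14(1-u_1^2)^2-\frac12|z|^2$, we have
$$\tfrac1{\sqrt2}(1-u_1^2)|\nabla u_1|\le e+50\,Ax^\perp\cdot x^\perp.$$
In the limit, for a.e. $t$,
$$\tfrac{2\sqrt2}3\,\mathcal H^1\llcorner\Sigma(t)\le\big(1+50|x|^2\operatorname{tr}Q\big)\mu_t.$$

If $Q=0$ a.e. on $\Sigma(t)$, this gives $\mathcal H^1(\Sigma(t))\le\pi/\sqrt2$. For small $t$ that contradicts (13). So for a.e. small $t$, we have $\operatorname{tr}Q>0$ on some circle of $\Sigma(t)$. By (14) and Theorem B(a), that circle moves more slowly than its curvature.

If $(\mu_t)$ were a Brakke flow, then $\partial_t\mu+\operatorname{div}(H\mu)$ would be a nonpositive distribution, hence a measure. Lemma 5 would give $\partial_t\chi_i+H\cdot\nabla\chi_i=0$. Then $v\cdot n=H\cdot n$ on $\Sigma(t)$ for a.e. $t$, a contradiction. ∎

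## 8. Proof of Theorem D

We use the relative energy method of [FHLS]. The additional point is that Theorem B bounds $Q$ by the excess energy.

On $\Sigma_{ij}(t)$, orient $n$ from phase $i$ to phase $j$, and write $\nu=\nu_{ij}$ and $\delta=\delta_{ij}$. Let $V=v\cdot n$ and
$$\mathcal E(t)=\mu_t(X)-\sum_i\int\chi_i\operatorname{div}\nu_i\,dx=(\mu_t-\pi_t)(X)+\int(1-\nu\cdot n)\,d\pi_t.$$
By Theorem B(a) and (4), for a.e. $t$,

$$(\mu_t-\pi_t)(X)+\int\operatorname{tr}Q\,d\mu_t+\int\big(|n-\nu|^2+\delta^2\big)d\pi_t\le C\mathcal E(t). \tag{15}$$

Take $\varphi=1$ and $Y=Vn+\frac12PB$ in (12). Then
$$2Y\cdot v-\mathsf aY\cdot Y=V^2+v\cdot B-V\,B\cdot n-\tfrac14QB\cdot B.$$
Also $\int v\cdot B\,d\mu_t=-\int(P-Q):\nabla B\,d\mu_t$. By (11),
$$\mu_t(X)\le\bar\pi_0(X)+\int_0^t\!\!\int\big(-V^2+V\,B\cdot n+P:\nabla B+C\operatorname{tr}Q\big)\,d\mu_s\,ds.$$
The sum of the first three terms is bounded above by a constant. By (15), we may integrate it against $\pi_s$ instead, and drop the last term, at a cost of $C\int_0^t\mathcal E$.

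The field $(B\cdot\nabla)\nu_i+\nu_i\operatorname{div}B-(\nu_i\cdot\nabla)B-B\operatorname{div}\nu_i$ is divergence free. So it has zero flux through the boundary of phase $i$. Adding these fluxes to the transport equations for the $\chi_i$ gives
$$\frac d{dt}\sum_i\int\chi_i\operatorname{div}\nu_i=\int\big[n\cdot D_t\nu+(V-B\cdot n)\operatorname{div}\nu+(\nu\cdot n)\operatorname{div}B-n\cdot(\nabla B)\nu\big]d\pi_t.$$
The differentiated quantity equals $\bar\pi_0(X)$ at $t=0$. Subtracting, we get
$$\mathcal E(t)\le\int_0^t\Big(C\mathcal E+\int\mathcal R\,d\pi_s\Big)ds,$$
where
$$\begin{aligned}\mathcal R={}&-(V+\operatorname{div}\nu)(V-B\cdot n)+(1-\nu\cdot n)\operatorname{div}B-(n-\nu)\cdot(\nabla B)(n-\nu)\\&-(n-\nu)\cdot\big(D_t\nu+(\nabla B)^{\mathsf T}\nu\big)-\tfrac12D_t|\nu|^2.\end{aligned}$$
The first term is at most $\frac14(\operatorname{div}\nu+B\cdot n)^2$. So (4) and (15) give $\int\mathcal R\,d\pi_s\le C\mathcal E(s)$. By Gronwall's lemma, $\mathcal E=0$ a.e.

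Thus, for a.e. $t\le t_*$, we have $Q=0$, and the measure $\mu_t=\pi_t$ is carried by the interfaces of $\bar\chi(t)$. Since $|\nabla_{x,t}\chi_i|\ll\mu$, the partition $\chi$ is constant on each component of the complement of their closed space-time track. Each such component reaches $t=0$, where $\chi=\bar\chi$. Hence $\chi=\bar\chi$ on $[0,t_*]$. ∎
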